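# Bose-Glass Ground State and Low-Energy Spin Fluctuations of Bond-Disordered Heisenberg Spin Gap Systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** Weakly coupled $S=\frac12$ Heisenberg dimers with random exchange constants are studied in a magnetic field, in order to decide whether the Bose-glass phase proposed from NMR for (CH$_3$)$_2$CHNH$_3$Cu(Cl$_x$Br$_{1-x}$)$_3$ exists in a microscopic spin model. For unfrustrated and smoothly distributed couplings, we prove that it does, in every spatial dimension. The spin correlations decay exponentially with a length that stays bounded down to $T=0$, while the ground-state susceptibility is finite and positive. The local spectral weight within the thermal frequency window is proportional to $T$ up to logarithmic factors, so the soft modes are neither gapped nor critical. For discrete disorder, we prove the absence of order outside a small set of fields. The proofs rest on a correlation inequality for Heisenberg magnets, which we derive from the Lee–Yang property.

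**Keywords:** quantum spin system, spin gap, bond randomness, Bose glass, spin-lattice relaxation, correlation inequality

---

A magnetic field acts on the triplet excitations of a spin gap system as a chemical potential. In a clean crystal, the triplets condense once the gap closes, and transverse magnetic order appears [1]. Fisher *et al.* [2] argued that bosons in a random medium have another possible ground state, the Bose glass, which is gapless and compressible but has only short-range correlations. Solid solutions of spin gap compounds have become a principal testing ground for this idea [3].

One such solid solution is (CH$_3$)$_2$CHNH$_3$Cu(Cl$_x$Br$_{1-x}$)$_3$, abbreviated as IPACu(Cl$_x$Br$_{1-x}$)$_3$. Bulk measurements assigned its Br-rich side to a singlet-dimer phase [4]. At $x=0.35$, however, Oosawa *et al.* [5] found a peak in the $^1$H-NMR relaxation rate $T_1^{-1}$ with no splitting of the line. Together with $\mu$SR data [6], they interpreted the peak as a soft mode toward a Bose-glass ground state, while noting that the existence of this phase was unsettled. Similar fluctuations were later found at other concentrations [7], and neutron diffraction gave evidence of a field-induced Bose glass at $x=0.95$ [8].

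Theoretically, the phase is supported by quantum Monte Carlo calculations [9] and by rare-region arguments [10]. Rigorous results are much more restricted. Localization has been proved for one-dimensional models that map onto free fermions [11], and in several regimes of interacting chains [12]. In higher dimensions, ground-state correlations are known to decay for the random transverse-field Ising model and for random quantum rotators [13], but neither has a density tuned by a chemical potential. To our knowledge, a compressible Bose glass has not been established for any short-range interacting model in two or more dimensions.

In this Letter, we prove that this phase exists in the bond-disordered Heisenberg model in any dimension $d$, and we determine the weight of its soft modes. The spin Hamiltonian is treated exactly, without reduction to an effective boson model.

Each cell $i\in\mathbb Z^d$ contains two $S=\frac12$ spins joined by an antiferromagnetic bond $J_i>0$. Interdimer bonds join spins in cells with $|i-j|=1$, where distances are taken in the maximum norm. The Hamiltonian is

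$$
H=\sum_{\langle ab\rangle}J_{ab}\,\mathbf S_a\cdot\mathbf S_b-h\sum_aS^z_a ,\tag{1}
$$

with $\hbar=k_{\rm B}=1$, $\beta=1/T$ and $|J_{ab}|\le1$. The couplings are independent, their laws are translation invariant, and $\mathbb E$ denotes the disorder average. We assume that there is no frustration: the spins fall into two classes, with antiferromagnetic bonds only between the classes and ferromagnetic bonds only within them. Alternating chains, and ladders with ferromagnetic rungs such as that proposed for IPACuCl$_3$ [14], have this sign structure.

A *box* $\Lambda$ is a rectangular set of $|\Lambda|$ cells with free boundaries, and $T=0$ means the limit $\beta\to\infty$ in a box. We call the disorder *smooth* if each $\ln|J_{ab}|$ has an absolutely continuous density $f$ with $\int f'^2/f\le I<\infty$. In that case $\rho$ denotes the probability density of $J_i$.

For spins $a,b$ in cells a distance $\ell$ apart, let $K_{ab}$ be the supremum of $|\langle S^+_aS^-_b\rangle|$ and $|\langle S^z_aS^z_b\rangle-\langle S^z_a\rangle\langle S^z_b\rangle|$ over all boxes and all $T\ge0$. Soft modes are measured by

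$$
\Gamma_{ab}=\frac{{\rm Tr}\,[e^{-\beta H/2}S^+_ae^{-\beta H/2}S^-_b]}{{\rm Tr}\,e^{-\beta H}},\qquad
\Gamma_{aa}=\int\frac{d\omega}{2\pi}\,\frac{\mathcal S_a(\omega)}{\cosh(\omega/2T)} ,\tag{2}
$$

where $\mathcal S_a(\omega)=\frac12\int dt\,e^{i\omega t}\langle\{S^+_a(t),S^-_a\}\rangle$. For an on-site hyperfine coupling, $T_1^{-1}\propto\mathcal S_a(\omega_{\rm NMR})$. Thus $\Gamma_{aa}/T$ is the normalized average of the relaxation spectrum over $|\omega|\lesssim T$, and is the usual imaginary-time estimator of $T_1^{-1}$ [15]. Below, $C$ and $c$ are positive constants independent of the box, the temperature and the interdimer strength $\lambda$.

**Theorem 1.** *Let the disorder be smooth. Fix $d$, $I$, $\rho$ and an interval $[h_1,h_2]\subset(0,\infty)$ on which $\rho>0$. If all interdimer bonds satisfy $|J_{ab}|\le\lambda$ with $\lambda$ sufficiently small, the following hold for every $h\in[h_1,h_2]$.*

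*(i) With probability one, for each $a$, $K_{ab}\le e^{-\ell/\xi}$ for all but finitely many $b$, where $\xi\le C/\ln(1/\lambda)$. Moreover, $\mathbb EK_{ab}\le e^{-c\ell/\ln\ell}$ for $\ell\ge2$.*

*(ii) The ground-state magnetization per dimer $m(h)$ is continuously differentiable, and $|dm/dh-\rho(h)|\le C\lambda^c$. In particular, $0<dm/dh<\infty$.*

*(iii) At sufficiently low $T$, uniformly in the box and the spin $a$,*

$$
c\,T\,|\ln T|^{-9d}\le\mathbb E\,\Gamma_{aa}\le C\,T\,|\ln T|^{5d}.\tag{3}
$$

**Theorem 2.** *Let the laws of the couplings be arbitrary, for example binary, and fix $h_2,\eta>0$. Suppose that each interdimer bond satisfies $|J_{ab}|\le\lambda$ with probability at least $1-\lambda$. If $\lambda$ is below a threshold depending only on $d$, $h_2$ and $\eta$, then (i) holds for all $h\in[0,h_2]$ outside a set of measure at most $\eta$.*

First, we derive an inequality for the multispin correlations of a fixed sample. Rotate one class of spins by $\pi$ about the $z$-axis, and put $n_a=S^+_aS^-_a$ and $\bar n_a=S^-_aS^+_a=1-n_a$. Up to a constant, each bond term becomes

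$$
-t\,(S^+_aS^-_b+S^-_aS^+_b)-w\,\Pi_{ab},\qquad t=w=|J_{ab}|/2 .\tag{4}
$$

Here $\Pi_{ab}=n_a\bar n_b+\bar n_an_b$ for an antiferromagnetic bond and $\Pi_{ab}=n_an_b+\bar n_a\bar n_b$ for a ferromagnetic one. We work in this frame from now on, and use only $0\le w\le t$.

A *point* consists of a spin $a$, an imaginary time in $[0,\beta)$, and one of the operators $S^\pm_a$. For a finite set $A$ of points, let $G_\Lambda(A)$ be the time-ordered thermal average of their product in $\Lambda$. Points at equal times are regarded as distinct and kept in a specified order. All matrix elements of $e^{-\tau H}$ are nonnegative, so $G\ge0$. Hölder's inequality for traces gives $G\le1$, and conservation of $S^z$ gives $G(A)=0$ for odd $|A|$. We claim that

$$
\sqrt{G(A\cup p)}\le\sum_{q\in A}\sqrt{G(p,q)\,G(A\setminus q)} .\tag{5}
$$

Call a polynomial *stable* if it is nonzero whenever all its variables have positive real parts. By Hurwitz's theorem, a limit of stable polynomials is stable or identically zero. We need the stability of

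$$
\Phi(z)=\sum_{A'\subset A\cup p}G(A')\prod_{q\in A'}z_q .
$$

This is a form of the Lee–Yang theorem of Asano and of Suzuki and Fisher [16], which has recently been applied to spectral gaps [17]. We include a proof.

Represent a matrix $M$ in the occupation basis by the polynomial $\sum M_{nn'}\prod_a\zeta_a^{n_a}\zeta_a'^{\,n'_a}$. The operator $1+zS^+$ gives $\zeta(\zeta^{-1}+\zeta'+z)$, which is stable, and $1+zS^-$ is similar. A Zeeman factor gives $1+e^{h\Delta\tau}\zeta\zeta'$, which is also stable.

For a bond, take the Trotter factor to first order in $\Delta\tau$. After the substitution $\zeta'_a=1/x_a$ and multiplication by $x_ax_b$, its polynomial is

$$
Q=w_1(x_ax_b+\zeta_a\zeta_b)+w_2(\zeta_ax_b+\zeta_bx_a)+w_3(\zeta_ax_a+\zeta_bx_b),
$$

with $\{w_1,w_2\}=\{1,1+w\Delta\tau\}$ and $w_3=t\Delta\tau$. The eigenvalues of this quadratic form are proportional to $w_1+w_2+w_3$, $w_1-w_2-w_3$, $w_2-w_1-w_3$ and $w_3-w_1-w_2$. Since $w\le t$, only the first is positive for small $\Delta\tau$. Let $\mathbf u$ have positive entries and $\mathbf v$ be real, so that $Q(\mathbf u)>0$. If ${\rm Im}\,Q(\mathbf u+i\mathbf v)=0$, then $\mathbf v$ is $Q$-orthogonal to $\mathbf u$ and hence $Q(\mathbf v)\le0$. The real part $Q(\mathbf u)-Q(\mathbf v)$ is then positive, so $Q$ is stable.

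The Trotter trace is obtained from the product of these polynomials by contracting pairs of variables $\zeta,\zeta'$. A contraction replaces $P_0+\zeta P_1$ by $P_0+\partial P_1/\partial\zeta'$, evaluated at $\zeta'=0$. It preserves stability by the following argument of Lieb and Sokal [18]. Unless $P_1\equiv0$, which is a trivial case, $P_1$ is stable. Both $P_0/P_1$ and $(\partial P_1/\partial\zeta')/P_1$ then have nonnegative real parts. By the open mapping theorem, their sum vanishes nowhere or everywhere. Identical vanishing is impossible at any stage, because all coefficients are nonnegative and the constant term is positive. Letting $\Delta\tau\to0$ shows that $\Phi$ is stable.

To obtain eq. (5), we may assume that $n=|A|$ is odd and $G(A\cup p)>0$. Put $z_p=1$ and $z_q=\alpha_qz$ with $\alpha_q>0$. Then $\Phi=\sum_{j=0}^n\phi_jz^j$ is a real polynomial with $\phi_0=1$, and its roots $-r_j$ satisfy ${\rm Re}\,r_j\ge0$. Since $n$ is odd, one $r_j$ is real and positive. Therefore $\phi_1\phi_{n-1}/\phi_n=(\sum_jr_j^{-1})(\sum_jr_j)\ge1$, which reads

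$$
G(A\cup p)\le\Big(\sum_q\alpha_qG(p,q)\Big)\Big(\sum_q\alpha_q^{-1}G(A\setminus q)\Big).
$$

The infimum over the $\alpha_q$ gives eq. (5). This reduction to one variable follows the approach of Anari *et al.* [19] to exchange inequalities for stable polynomials.

Next, we use eq. (5) to compare a box $\Lambda$ with an isolated smaller box $B\subset\Lambda$. By eq. (4), each bond term is a sum of four monomials in $S^\pm$. An *event* $e$ is such a monomial on a bond between $B$ and $\Lambda\setminus B$, together with a time. We regard it as a set of two or four points. The measure $d\mu(e)$ sums over the monomials, with weight $t$ or $w$, and integrates over the time. For a set $P$ of points, the Dyson expansion in these bonds is

$$
G_\Lambda(P)=\int d\Omega\;U(P,\Omega),\qquad
U(P,\Omega)=G_B\big((P\cup\Omega)\cap B\big)\,G_{\Lambda\setminus B}\big((P\cup\Omega)\setminus B\big).
$$

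Here $\Omega$ is a finite set of events, and $d\Omega\propto\sum_nd\mu^n/n!$ is normalized so that $G_\Lambda(\emptyset)=1$.

Let $p$ be a point in $B$. Apply eq. (5) to the factor $G_B$ in $\sqrt{U(P\cup p,\Omega)}$, so that $p$ is paired with a point $q$ of $P$ or of an event. Multiply by $\sqrt{U(P\cup p,\Omega)}$ and integrate, using the identity

$$
\int d\Omega\sum_{e\in\Omega}F(e,\Omega\setminus e)=\int d\mu(e)\int d\Omega\,F(e,\Omega).
$$

The Cauchy–Schwarz inequality for $d\Omega$ then gives, with $G=G_\Lambda$,

$$
\begin{aligned}
G(P\cup p)\le{}&\sum_{q\in P\cap B}\sqrt{G_B(p,q)\,G(P\setminus q)\,G(P\cup p)}\\
&+\int d\mu(e)\sum_{q\in e\cap B}\sqrt{G_B(p,q)\,G(P\cup e\setminus q)\,G(P\cup e\cup p)} .
\end{aligned}\tag{6}
$$

A point on either end of a bond between $B$ and $\Lambda\setminus B$ will be called a *boundary point*. Fix a cell $i\in B$ and define

$$
\sigma=\sup_{p,q}\sqrt{G_B(p,q)},\qquad
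\kappa=\sup_p\int d\mu(e)\sum_{q\in e\cap B}\sqrt{G_B(p,q)},
$$

where $p$ lies in cell $i$ and $q$ is a boundary point in $B$. The last term of eq. (6) is at most $\kappa$. Also, $x\le\sqrt{xx'}+\kappa$ implies $x\le x'+2\kappa$. Hence, for points $p,p'$ and a spin $a$ in cell $i$, and a point $y$ outside $B$,

$$
G_\Lambda(p,y)\le\kappa,\qquad G_\Lambda(p,p')\le G_B(p,p')+2\kappa,\tag{7}
$$

$$
|\langle n_aO\rangle_\Lambda-\langle n_a\rangle_B\langle O\rangle_\Lambda|\le2\kappa .\tag{8}
$$

In eq. (8), $O$ is $1$ or $n_b$ with $b$ outside $B$. The upper bound follows by writing $n_a$ as a pair of points, and the lower bound by doing the same for $\bar n_a$.

The main consequence of eq. (6) is the multiplicative bound

$$
\sqrt{G_\Lambda(p,y)}\le3(\sigma+5\kappa)\,\sup_r\sqrt{G_\Lambda(r,y)},\tag{9}
$$

where $r$ runs over the boundary points. To prove it, let $s$ be the left side and $M$ the supremum on the right. Put $X=\sigma+5\kappa$ and $M'=\sup_r\sqrt{G(p,r)}$.

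Equation (5) gives $\sqrt{G(p\cup r\cup e)}\le5M'$. Equation (6) with $P=\{r\}$ then gives $M'^2\le\sigma M'+5\kappa M'$, so $M'\le X$. Equation (5) also gives

$$
\sqrt{G(y\cup e\setminus q)}\le3M,\qquad\sqrt{G(p\cup y\cup e)}\le s+12M'M .
$$

With $P=\{y\}$ and $\kappa\le X/5$, eq. (6) becomes $s^2\le\frac35XM(s+12XM)$. This implies $s\le3XM$, which is eq. (9).

Equation (9) plays the role of the Simon–Lieb inequality for classical ferromagnets [20]. An inequality of that kind was recently obtained for the quantum XY model [21]. The square-root form found here includes the $S^zS^z$ interaction up to the isotropic point, in an arbitrary longitudinal field.

We now control the time integral in $\kappa$. For a box $R$ with $V$ spins, let $E_N$ and $Z_N$ be the lowest energy and the partition function in the sector with $N$ up spins. Put $Z=\sum_NZ_N$ and $\delta_R=\min_N|E_{N+1}-E_N|$. For two points separated by $\tau\le\beta/2$ on the time circle,

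$$
G_R(p,q)\le\exp(1-\delta_R\tau/2V).\tag{10}
$$

This is trivial if $\beta\delta_R<2V$. Otherwise, Hölder's inequality bounds $G_R$ by $Z^{-1}\sum_NZ_N^{1-\tau'/\beta}Z_{N+1}^{\tau'/\beta}$, where $\tau'$ is $\tau$ or $\beta-\tau$. Since $e^{-\beta E_N}\le Z_N\le2^Ve^{-\beta E_N}$, the smaller of $Z_N$ and $Z_{N+1}$ is at most $e^{-\beta\delta_R/2}$ times the larger. Thus $G_R\le2e^{-\delta_R\tau/2}$, which implies eq. (10). If also $\sqrt{G_R}\le\sigma$ at all times, a weighted geometric mean of the two bounds gives

$$
\int_0^\beta d\tau\,\sqrt{G_R(p,q)}\le\frac{CV}{\epsilon\,\delta_R}\,\sigma^{1-\epsilon}\qquad(0<\epsilon\le1).\tag{11}
$$

No information on excitations within a sector is needed.

Small values of $\delta_R$ are rare, as in Wegner's estimate for a single particle [22]. We need this in the form

$$
\mathbb E\,\delta_R^{-1/2}\le W|R|^3\quad\text{for all boxes }R,\tag{12}
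$$

with $W\ge1$ independent of $\lambda$. Write $E_{N+1}-E_N=\Delta_N-h$. The quantity $\Delta_N$ does not depend on $h$, and it is multiplied by $e^u$ when all couplings are.

For smooth disorder and $x\le h/2$, the condition $|e^u\Delta_N-h|<x$ confines $u$ to an interval of length at most $3x/h$. On each line along which all $\ln|J_{ab}|$ shift by $u$, their joint density $\mathcal P$ is at most $\int|\partial_u\mathcal P|\,du$. Integrating this bound over the lines gives $\mathbb E|\sum f'/f|\le C\sqrt{I|R|}$, where the sum is over the bonds of $R$. Summing over $N$, we obtain

$$
{\rm Prob}(\delta_R<x)\le C|R|^{3/2}x .\tag{13}
$$

After $C$ is enlarged, this holds for all $x$ and all $h\ge h_1$, and it implies eq. (12).

For arbitrary disorder, we use instead $\int_0^{h_2}\delta_R^{-1/2}dh\le4V\sqrt{h_2}$. The sum $\sum_R|R|^{-3}\,\mathbb E\,\delta_R^{-1/2}$ over all shapes of boxes therefore has an integral over $h$ of at most $8\sqrt{h_2}\,(\pi^2/6)^d$. By Markov's inequality, eq. (12) holds with $W=1+C/\eta$ outside a set of fields of measure $\eta$.

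We next prove (i) by an induction on length scales, which borrows from the multiscale and fractional-moment methods for Anderson localization [23]. Let $B_L(i)$ be the cube of cells within distance $L\ge1$ of $i$. Take $B=\Lambda\cap B_L(i)$ and define

$$
Y_L(i)=\min\{1,\ \sup\,3(\sigma+5\kappa)\}.
$$

The supremum is over all boxes $\Lambda\ni i$, all $\beta$, and all allowed values of the couplings not contained in $B_L(i)$. Thus $Y_L(i)$ depends only on the bonds inside $B_L(i)$.

Consider all boxes $R$ with $i\in R\subset B_L(i)$. Let $D_L$ be the largest value of $\max(1,\delta_R^{-1})$ among them. Let $\sigma_L$ be the supremum of $\sqrt{G_R(p,q)}$ over these boxes and over $\beta$, with $p$ in cell $i$ and $q$ at distance $L$ from it. Equations (11) and (12) give

$$
Y_L\le CL^{2d}\epsilon^{-1}D_L\,\sigma_L^{1-\epsilon},\qquad\mathbb E\,D_L^{1/2}\le CWL^{5d},\tag{14}
$$

with $C$ depending only on $d$.

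For points $p,q$ in cells $i,j$ with $|i-j|=2L+2$, we have in every box

$$
\sqrt{G(p,q)}\le Y_L(i)\,Y_L(j).\tag{15}
$$

To see this, apply eq. (9) around $i$. The resulting boundary points lie outside $B_L(j)$, so eq. (9) can be applied again around $j$, followed by $G\le1$. Either step is omitted if the corresponding $Y_L$ equals 1. The two cubes are disjoint, so the factors in eq. (15) are independent.

Now set $L_{k+1}=2L_k+2$, $\theta_k=1/(2k+2)$ and $\epsilon_k=2^{-k-2}$. Write $\|F\|_\theta=(\mathbb EF^\theta)^{1/\theta}$ and $\|Y_{L_k}\|_{\theta_k}=e^{-g_k}$. Summing the $\theta_k$-th power of eq. (15) over $j$ gives

$$
\|\sigma_{L_{k+1}}\|_{\theta_k}\le(CL_{k+1}^d)^{2k+2}e^{-2g_k}.
$$

Apply Hölder's inequality, with $1/\theta_{k+1}=2+1/\theta_k$, to eq. (14). Using $\|\sigma^{1-\epsilon}\|_\theta\le\|\sigma\|_\theta^{1-\epsilon}$ and $\epsilon_k^{-1}\le L_{k+1}$, we find

$$
g_{k+1}\ge2(1-\epsilon_k)\,g_k-C(k+1)\ln(2WL_{k+1}).
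$$

Divide by $\prod_{j\le k}2(1-\epsilon_j)$, which lies between $2^k$ and $2^{k+1}$, and sum over $k$. Since $L_k+2=2^k(L_0+2)$, the subtracted terms add up to at most $C_1\ln(2WL_0)$, where $C_1$ depends only on $d$. We arrive at the finite-size criterion

$$
g_0\ge2C_1\ln(2WL_0)\quad\Longrightarrow\quad g_k\ge2^{k-2}g_0\ \text{ for all }k.\tag{16}
$$

Weak interdimer coupling has not been used so far.

We verify the criterion with $L_0=1$. Suppose that the interdimer bonds of cell $i$ are at most $\lambda$ in magnitude. When $B$ is this single cell, eq. (11) with $\epsilon=1$ gives $\kappa\le C\lambda D_1$. Equation (7) then gives $\sigma_1^2\le C\lambda D_1$, and eq. (14) with $\epsilon=\frac12$ gives $Y_1\le C\lambda^{1/4}D_1^{5/4}$. In Theorem 2 the supposition fails with probability at most $C\lambda$. Since $Y_1\le1$, in both cases

$$
\mathbb EY_1^{1/2}\le\mathbb EY_1^{2/5}\le CW\lambda^{1/10}.
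$$

For small $\lambda$, therefore, $g_0\ge\frac1{10}\ln(1/\lambda)$ and eq. (16) applies. It follows that

$$
\mathbb EY_{L_k}\le\mathbb EY_{L_k}^{\theta_k}\le\exp\Big[-\frac{2^kg_0}{8(k+1)}\Big].\tag{17}
$$

By Markov's inequality, the probability that $Y_{L_k}>e^{-2^kg_0/8}$ is at most $\exp[-2^kg_0/(16(k+1))]$. This is summable, so almost surely it happens for only finitely many $k$. Given $\ell\ge2$, choose $k$ with $L_k<\ell\le L_{k+1}<6\cdot2^k$. Equations (8) and (9) give $K_{ab}\le Y_{L_k}(i)$, where $i$ is the cell of $a$. This proves (i) with $\xi=48/g_0$, and with it Theorem 2.

We turn to the susceptibility. For a bounded function $F$ of the couplings in a box $R$, define

$$
\mathcal DF=\frac d{du}\,\mathbb E\,F(e^uJ)\Big|_{u=0}=-\mathbb E\Big[F\sum f'/f\Big].
$$

The terms $f'/f$ are independent and have mean zero, so $|\mathcal DF|\le C(|R|\,\mathbb EF^2)^{1/2}$.

Let $F_k$ be $\langle n_a\rangle$ in $\Lambda\cap B_{L_k}(i)$, and let $F_{-1}$ be its value in the isolated dimer. Equation (8) gives $|F_{k+1}-F_k|\le Y_{L_k}$ and $|F_0-F_{-1}|\le\min(1,C\lambda D_1)$. Summing these differences and using eq. (17), we obtain

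$$
|\mathcal D\langle n_a\rangle_\Lambda-\mathcal DF_{-1}|\le C\lambda^{1/4}+C\sum_{k\ge0}L_{k+1}^{d/2}\,(\mathbb EY_{L_k})^{1/2}\le C\lambda^c ,\tag{18}
$$

uniformly in $\Lambda$, $T$ and $h\ge h_1$.

At $T=0$, each $F_k$ depends only on the ratios $J_{ab}/h$, so $\mathcal DF_k=-h\,d\,\mathbb EF_k/dh$. This derivative is continuous in $h$, because translation is continuous on the integrable functions $f'$. For the full cubes $B_{L_k}(i)$, eqs. (17) and (18) show that $\mathbb EF_k$ and its derivative converge uniformly as $k\to\infty$. By eq. (8), the limits for the two spins of a dimer add up to $1+m(h)$, where $m$ is the averaged bulk magnetization.

In the isolated dimer, $F_{-1}=1$ for $J_i<h$ and $F_{-1}=\frac12$ for $J_i>h$. Hence $\mathcal DF_{-1}=-h\rho(h)/2$, and eq. (18) proves (ii). A spin gap would produce a plateau in $m(h)$, so the system is gapless throughout the interval.

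It remains to prove (iii). Choose $k$ with $(\ln T)^2\le L_k\le2(\ln T)^2+2$, and put $B=\Lambda\cap B_{L_k}(i)$. Equations (7) and (10) give

$$
\Gamma_{aa}\le\exp(1-\beta\delta_B/4V)+Y_{L_k},
$$

where $V=2|B|$. By eq. (13), the first term has an average of at most $C|B|^{5/2}T$. By eq. (17), the average of the second is $o(T)$. This is the upper bound in eq. (3).

For the lower bound, $\mathcal DF_{-1}\to-h\rho(h)/2$ as $T\to0$ by dominated convergence. Equation (18) thus gives $|\mathcal D\langle n_a\rangle_\Lambda|\ge c$ for small $\lambda$ and $T$. The exchange part $H_{\rm ex}$ of eq. (1) commutes with $H$, so

$$
\mathcal D\langle n_a\rangle_\Lambda=-\beta\,\mathbb E\big[\langle n_a(\beta/2)H_{\rm ex}(0)\rangle-\langle n_a\rangle\langle H_{\rm ex}\rangle\big].\tag{19}
$$

Write $n_a(\beta/2)$ as two points $p,p'$, and let $e$ be any monomial of $H_{\rm ex}$ at time $0$. Since $H$ is real and symmetric, the correlation of $p$ or $p'$ with a point of $e$ on spin $b$ is either $0$ or $\Gamma_{ab}$. Applying eq. (5) to $p$ and then to $p'$ gives

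$$
\sqrt{G(p\cup p'\cup e)}\le\sqrt{G(p,p')\,G(e)}+12\max_{b\in e}\Gamma_{ab}.
$$

The same holds for $\bar n_a$. As in eq. (8), the covariance of $n_a(\beta/2)$ with $e$ is therefore at most $24\max_{b\in e}\Gamma_{ab}$ in magnitude. Equation (19) now yields

$$
\sum_b\mathbb E\,\Gamma_{ab}\ge cT.
$$

By eqs. (9) and (17), spins farther than $L_k$ from $a$ contribute $o(T)$ to this sum. For the remaining spins, which number at most $C|\ln T|^{2d}$, we use $\Gamma_{ab}\le\sqrt{\Gamma_{aa}\Gamma_{bb}}$. This holds because $\Gamma$ is a Gram matrix. With the upper bound already proved, we find

$$
cT\le C|\ln T|^{2d}\big(T|\ln T|^{5d}\;\mathbb E\,\Gamma_{aa}\big)^{1/2}.
$$

This is the lower bound in eq. (3), and the proof of Theorem 1 is complete.

The same proof covers hard-core bosons on $\mathbb Z^d$ with weak hopping, in a random potential whose density obeys $\int f'^2/f<\infty$. This is the hard-core limit of the model of ref. [2]. Each cell then holds one spin, $w=0$ in eq. (4), and the field depends on the site, none of which affects eqs. (5)–(11). In eqs. (13), (18) and (19), a uniform shift of the potential replaces the scaling of the couplings, and the particle number replaces $H_{\rm ex}$. Statements (i)–(iii) follow, with $h$ the chemical potential and $\rho$ the density of the potential.

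Finally, we compare these results with the observations on IPACu(Cl$_x$Br$_{1-x}$)$_3$. Statement (i) excludes a spontaneous moment at any wave vector and any temperature. By eq. (8), the induced moment $\langle S^z_a\rangle$ is fixed by the nearby bonds, so the NMR line is inhomogeneous but is not split by ordering. Statement (iii) shows that the thermally averaged relaxation spectrum $\mathbb E\Gamma_{aa}/T$ nevertheless remains constant up to logarithms as $T\to0$. This contrasts with the activated relaxation found at $x=0$ [5]. The coexistence of soft fluctuations and an absence of order, inferred in refs. [5–7], is thus a property of the Heisenberg model itself.

These soft modes do not signal a transition at $T=0$, since the correlation length stays bounded. They are instead accompanied by a finite slope of the magnetization curve, and such a slope has been reported for Br-rich crystals (see ref. [7]). The proton frequency of 127 MHz used in ref. [5] corresponds to $h\approx4$ K for $g\approx2$. A Bose glass at that field therefore requires regions whose excitation energy is far below the 98 K gap of the bromide.

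The comparison has clear limits. We have not estimated the threshold for $\lambda$, and we do not claim that the couplings of the $x=0.35$ crystal satisfy it. Equation (3) concerns a frequency average at low $T$, so it does not give the peak at 7.5 K, and Theorem 1 does not cover zero field. We also do not expect that the exceptional fields in Theorem 2 can be removed, since simulations with discrete disorder find order when the field is tuned to an impurity level [24].

In summary, we have proved that weakly coupled, unfrustrated Heisenberg dimers with smooth bond randomness form a Bose glass in a magnetic field, in any dimension. The correlations decay exponentially down to $T=0$, the ground-state susceptibility is finite and positive, and the local soft-mode weight is linear in $T$ up to logarithms. The inequality (9) and the criterion (16) hold at any coupling strength, and reduce the absence of order in other unfrustrated random magnets to eq. (12) and an estimate at one finite length scale.
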